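\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumptions}[thm]{Assumptions}
\newtheorem{definition}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tH}{\widetilde H}
\newcommand{\tL}{\widetilde L}
\newcommand{\tU}{\widetilde U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wro}{\mathrm w}

\title{Efimov resonances and the zero-range limit\\ for three bosons with two-body bound states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study three identical bosons whose pair potential has a zero energy resonance together with any number of bound states. For dilation analytic potentials we prove that one number $U$ in the closed unit disc governs the embedded threshold at zero. If $|U|=e^{-2\eta}$ with $\eta<\pi s/2$, where $s\approx1.00624$, the resonances near zero form a sequence $E_n\sim-\kappa_*^2e^{2i\eta/s}e^{-2\pi n/s}$. When the range $\eps_n$ of the forces tends to zero, the resolvents converge weakly if and only if $\eps_n^{-2is}U$ converges, and the limit is a Minlos--Faddeev operator with an absorbing boundary condition. This justifies the Braaten--Hammer model of Efimov states in real atoms at infinite scattering length. For exponentially decaying pair potentials with a bound state and generic three-body forces we also show that $|U|<1$, so that no zero-range limit is unitary.
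\end{abstract}

\tableofcontents

\section{Introduction}
This paper is prompted by a mismatch between the Efimov effect of the mathematical literature and the one seen in the laboratory. Efimov \cite{Efimov} predicted that three identical bosons have infinitely many bound states when their pair interaction has a zero energy resonance. Consecutive energies should have the limiting ratio $e^{-2\pi/s}$, where $s\approx1.00624$ is the positive solution of
\begin{equation}\label{sEq}
s\cosh\frac{\pi s}{2}=\frac{8}{\sqrt3}\sinh\frac{\pi s}{6}.
\end{equation}
The existence of these states was proved by Yafaev \cite{Yafaev} and by Ovchinnikov and Sigal \cite{OS}. Sobolev \cite{Sobolev} and Tamura \cite{Tamura} found the leading term of their counting function. The geometric law itself has been derived in zero-range models \cite{MF,FFT,BFT}, and Lakaev \cite{Lakaev} recently found an Efimov sequence in a spectral gap of a lattice model.

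All these results concern isolated eigenvalues, and in the continuum they assume that two particles have no bound state. The alkali atoms used in experiments since \cite{Kraemer} have many. Such \emph{dimers} place continuous spectrum underneath the Efimov states. Zero becomes an embedded threshold, and a trimer can decay into a dimer and a fast atom. It is through this decay that Efimov states are usually detected.

Physicists expect the trimers to survive as resonances; see for example \cite{NSE}. Braaten and Hammer \cite{BH1,BH2} proposed that all the dimers together act through a single \emph{inelasticity parameter} $\eta$. A wave falling towards the triple collision should return with probability $e^{-4\eta}$, and for small $\eta$ each trimer should acquire the relative width $4\eta/s$. Werner \cite{Werner} observed that the trimers of this model disappear at $\eta=\pi s/2$. The model is widely used to interpret experiments. As far as we know it has not been derived from the Schr\"odinger equation, and not even the existence of infinitely many resonances has been proved.

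Closely related is the question of what becomes of the Hamiltonian when the range of the forces tends to zero. For two particles \cite{AGHH}, and for more particles in one and two dimensions \cite{BCFT,GH2}, the known limits are self-adjoint contact Hamiltonians. For three bosons in space the ground state energy diverges; see the discussion in \cite{GH3}. We answer both questions, in the presence of dimers, for analytic potentials with infinite scattering length.

\subsection{Three bosons at a two-body resonance}
With the centre of mass removed, a configuration is a point $X\in\R^6$, and we write $R=|X|$. Each pair $\alpha\in\mathbb Z/3$ has orthonormal Jacobi coordinates $X=(x_\alpha,y_\alpha)\in\R^3\times\R^3$, related by
\[
x_{\alpha+1}=-\tfrac12x_\alpha+\tfrac{\sqrt3}2y_\alpha,\qquad y_{\alpha+1}=-\tfrac{\sqrt3}2x_\alpha-\tfrac12y_\alpha .
\]
The pair collides on the plane $\Pi_\alpha=\{x_\alpha=0\}$. A function is \emph{symmetric} if it is invariant under the three reflections $x_\alpha\to-x_\alpha$. On the space $\mathcal H$ of symmetric functions in $L^2(\R^6)$ we consider
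\[
H_\eps=-\Delta+\eps^{-2}\sum_\alpha V(|x_\alpha|/\eps)+\eps^{-2}V_0(X/\eps),\qquad H:=H_1 .
\]
The three-body potential $V_0$ may be zero. Since $H_\eps$ is unitarily equivalent to $\eps^{-2}H$, the zero-range limit and the threshold at zero are two views of one problem.

A good example is $V(r)=-12/\cosh^2r$. The radial operator $-d^2/dr^2+V$ has the bounded zero energy solution $5\tanh^3r-3\tanh r$ and the bound state $\tanh r/\cosh^2r$, of energy $-4$.

\subsection{Main result on Efimov resonances}
We attach to $H$ a reflection coefficient $U$ with $|U|=e^{-2\eta}\le1$. For $\eps_n\to0$ we show that the resolvents of $H_{\eps_n}$ converge weakly exactly when $\eps_n^{-2is}U$ converges (Theorem \ref{MainLimit}). If $U\neq0$ this means that
\[
\frac{s}{\pi}\ln\eps_n\quad\text{converges modulo }1 .
\]
The limits form a circle of contact Hamiltonians, which are dissipative when $\eta>0$. If $\eta<\pi s/2$, the resonances of $H$ near zero obey Efimov's law with a complex prefactor (Theorem \ref{MainRes}):
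\begin{equation}\label{Law}
E_n=-\kappa_*^2\,e^{2i\eta/s}\,e^{-2\pi n/s}\,(1+o(1)).
\end{equation}
In particular the widths $\Gamma_n=-2\im E_n$ satisfy $\Gamma_n/|E_n|\to2\sin(2\eta/s)$.

The guiding idea is that of Bjerg and Solovej \cite{BS}, who studied Thomas--Fermi mean-field atoms of large charge. There the regular zero energy solution oscillates in the logarithmic (Langer) variable. Its phase fixes the boundary condition of the limiting operator, and the operators converge exactly when this phase does. We use the same mechanism in the variable $\ln R$. The obstacle is that dimers leave the collision with arbitrarily large momentum, so compactness is lost. A complex dilation closes the dimer channels, and the phase of the zero energy solution then becomes complex, with imaginary part $\eta$.

Several tools are borrowed. Complex dilations come from \cite{AC,BC}. Lemma \ref{Pair} adapts the two-body argument of \cite[Section I.1.2]{AGHH}, and Lemma \ref{ThreeShell} is a three-annulus lemma of the kind used by L.~Simon \cite{Simon}. Absorbing boundary conditions for inverse square potentials go back to Nelson \cite{Nelson}.

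Section \ref{sec2} gives the precise statements, and Section \ref{sec3} proves the two main theorems. Section \ref{sec4} shows that absorption really takes place.

\section{Main results for dilation analytic potentials}\label{sec2}
\begin{assumptions}\label{Ass}
There are $b>3$ and $0<\beta_0\le\pi/4$ such that:
\begin{itemize}
\item[1)] $V$ is real on $\R_+$ and analytic in the sector $|\arg r|<\beta_0$, where it satisfies $|V(r)|\le C(1+|r|)^{-b}$.
\item[2)] $V_0$ is real and symmetric, and $\theta\mapsto(1+R)^bV_0(e^\theta X)$ extends from $\R$ to an analytic $L^\infty$-valued function on $|\im\theta|<\beta_0$.
\item[3)] With $h=-\Delta+V(|x|)$ on $\R^3$, the even solutions of $h\varphi=0$ that vanish at infinity are the multiples of one non-zero radial function.
\end{itemize}
\end{assumptions}
Condition 3) says that zero is a resonance, and not an eigenvalue, for two bosons. The negative spectrum of $h$ is unrestricted, and van der Waals tails are allowed. The example above satisfies 3), because $\cosh r\ge\sqrt2\,r$ gives $V+\ell(\ell+1)r^{-2}\ge0$ for $\ell\ge2$.

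We write $(f,g)=\int fg$ and $\langle f,g\rangle=(\bar f,g)$. Put $f_\theta(X)=e^{3\theta}f(e^\theta X)$ and
\[
H(\theta)=-e^{-2\theta}\Delta+\sum_\alpha V(e^\theta|x_\alpha|)+V_0(e^\theta X),
\]
and define $h(\theta)$ and $H_\eps(\theta)$ likewise. We need the following part of the Aguilar--Balslev--Combes theorem \cite{AC,BC}, \cite[Section XIII.10]{RS}, which is unaffected by the relatively compact term $V_0$. For $0\le\im\theta<\beta_0$, the open upper half-plane lies in the resolvent sets of $h(\theta)$ and $H(\theta)$. Moreover,
\begin{equation}\label{ABC}
(f,(H-z)^{-1}g)=(f_\theta,(H(\theta)-z)^{-1}g_\theta),\qquad\im z>0,
\end{equation}
if $f_\theta$ and $g_\theta$ continue analytically in $L^2$ to a strip containing $\R$ and $\theta$. The right side continues the left side through the continuous spectrum. The discrete eigenvalues of $H(i\beta)$ are called \emph{resonances}; real ones are included.

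Let $\cP$ be the real span of the functions $p(X)e^{-aR^2}$, with $p$ a real symmetric polynomial and $a>0$. These functions are admitted in \eqref{ABC} and in 2). For each $\theta$ in the strip, $\{f_\theta:f\in\cP\}$ is total in $\mathcal H$.

Our next task is to define the limiting operators. On the unit sphere $S^5$ put $\sin\vartheta_\alpha=|x_\alpha|$ and $\Sigma_\alpha=\Pi_\alpha\cap S^5$. Choose a symmetric, rotation invariant function $J_0>0$ which is smooth away from the $\Sigma_\alpha$ and equals $1/\sin\vartheta_\alpha$ near $\Sigma_\alpha$. Then $Q=J_0^{-1}(4-\Delta_{S^5})J_0$ equals $1$ near each $\Sigma_\alpha$ and is bounded. Let $A$ be the self-adjoint operator of the closed form
\[
\mathfrak a[J_0f]=\int_{S^5}J_0^2\bigl(|\nabla f|^2+Q|f|^2\bigr),
\]
defined for all symmetric $f$ with $J_0f$ and $J_0\nabla f$ in $L^2$. This is $4-\Delta_{S^5}$ with contact interactions of infinite scattering length.

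\begin{pro}\label{Angular}
The operator $A$ has compact resolvent. Its eigenvalues satisfy $\lambda_0=-s^2$ and $1<\lambda_1\le\lambda_2\le\cdots$. The first eigenfunction is a multiple of $\sum_\alpha\sinh(s(\frac\pi2-\vartheta_\alpha))/\sin2\vartheta_\alpha$.
\end{pro}
This is essentially Efimov's computation; a proof is given in Subsection \ref{subAng}. Let $\{\phi_k\}$ be a real orthonormal eigenbasis. The expansion $\psi=R^{-2}\sum_ku_k(R)\phi_k$ identifies $\mathcal H$ with $\bigoplus_kL^2(\R_+,R\,dR)$. Put
\[
\ell_k=-\frac1R\frac{d}{dR}R\frac{d}{dR}+\frac{\lambda_k}{R^2}.
\]
For $k\ge1$ this is limit point at both ends. Each $u_0$ in the maximal domain of $\ell_0$ has the form $u_0=d^+R^{is}+d^-R^{-is}+O(R)$ near zero.

\begin{definition}
Let $L$ be $\bigoplus_k\ell_k$ on its maximal domain. For $U\in\C\cup\{\infty\}$, let $L_U$ be its restriction by the condition $d^+=Ud^-$, which means $d^-=0$ if $U=\infty$.
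\end{definition}
For $|U|=1$ these are the operators of Minlos and Faddeev \cite{MF}. Integration by parts, and scaling by real $\theta$, give
\begin{equation}\label{Flux}
\im\langle\psi,L\psi\rangle=s\bigl(|d^+|^2-|d^-|^2\bigr),\qquad (L_U\psi)_\theta=e^{-2\theta}L_{e^{2is\theta}U}\,\psi_\theta .
\end{equation}
For $z=-\kappa^2$ with $\operatorname{Re}\kappa>0$, the decaying solution of $\ell_0u=zu$ is the Bessel function $K_{is}(\kappa R)$. Its ratio $d^+/d^-$ is
\[
\gamma(\kappa)=-\frac{\Gamma(1-is)}{\Gamma(1+is)}\Bigl(\frac\kappa2\Bigr)^{2is},\qquad|\gamma(\kappa)|=e^{-2s\arg\kappa}.
\]
The resolvents of two operators $L_U$ differ by a rank one term, whose coefficient is a M\"obius function of $U$ with its pole at $\gamma(\kappa)$; see \cite{DR} for a full account. Hence $(L_U-z)^{-1}$ exists and is analytic in $(U,z)$ when $z\notin[0,\infty)$ and $\gamma(\kappa)\ne U$. The solutions of $\gamma(\kappa)=U$ give algebraically simple eigenvalues. For $|U|\le1$ the operators $e^{-i\tau L_U}$, $\tau\ge0$, form a contraction semigroup.

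\begin{thm}\label{MainLimit}
Under Assumptions \ref{Ass} there is a unique $U\in\C$, $|U|\le1$, with the following property. Let $\eps_n\to0$ and $\im z>0$. Then $(H_{\eps_n}-z)^{-1}$ converges weakly if and only if $\eps_n^{-2is}U$ converges to some number $U'$. In that case
\[
(H_{\eps_n}-z)^{-1}\longrightarrow(L_{U'}-z)^{-1}\quad\text{and}\quad e^{-i\tau H_{\eps_n}}\longrightarrow e^{-i\tau L_{U'}}\quad(\tau\ge0)
\]
weakly. The convergence of the resolvents is strong if and only if $|U|=1$.
\end{thm}
Write $|U|=e^{-2\eta}$ with $\eta\in[0,\infty]$. If $U\ne0$, choose $\kappa_*>0$ with $\gamma(\kappa_*)=U/|U|$.

\begin{thm}\label{MainRes}
Under Assumptions \ref{Ass}, let $0<\beta<\beta_0$ and $-2\beta<a_1<\pi<a_2<2\pi-2\beta$. Consider the spectrum of $H(i\beta)$ in $\{0<|z|<r,\ a_1\le\arg z\le a_2\}$ for sufficiently small $r$.
\begin{itemize}
\item[a)] If $\pi+2\eta/s<a_2$, it consists of algebraically simple eigenvalues $E_n$, $n\ge n_0$, which satisfy \eqref{Law}.
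\item[b)] If $\pi+2\eta/s>a_2$, it is empty.
\end{itemize}
\end{thm}
Since $\beta$ may be taken small, case a) is available whenever $\eta<\pi s/2$. For the last theorem we give $\cP$ the norm $\sup_{|\theta|\le\beta_0/2}\|(1+R)^bV_0(e^\theta X)\|_\infty$.

\begin{thm}\label{MainGen}
Let $V$ satisfy 1) and 3), with $|V(r)|\le Ce^{-c|r|}$ in the sector for some $c>0$, and suppose that $h$ has a negative eigenvalue. Then $0<\eta<\infty$ for all $V_0$ in an open dense subset of $\cP$. On this subset $\eta$ takes arbitrarily small values.
\end{thm}

\noindent\textbf{Remark.} Theorems \ref{MainRes} and \ref{MainGen} together give local potentials with infinitely many non-real resonances obeying \eqref{Law}. The first two theorems need no genericity assumption and allow $V_0=0$. We do not, however, compute $U$, and we do not decide whether $0<\eta<\pi s/2$ for a prescribed $V$ with $V_0=0$. Finite scattering lengths are not treated.

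\section{Proofs}\label{sec3}
\subsection{Setup and strategy}
Fix $0<\beta<\beta_0$. Constants may depend on $V$, $V_0$ and $\beta$. For a potential $P$ we write $\widetilde P(X)=e^{2i\beta}P(e^{i\beta}X)$, and we put $W(x)=e^{2i\beta}V(e^{i\beta}|x|)$ and $W_\eps=\eps^{-2}W(\cdot/\eps)$. Our main object is
\[
\tH_\eps=e^{2i\beta}H_\eps(i\beta)=-\Delta+\sum_\alpha W_\eps(x_\alpha)+\eps^{-2}\widetilde V_0(X/\eps),\qquad\tH:=\tH_1 .
\]
It is symmetric with respect to $(\cdot,\cdot)$. Its dimer thresholds have imaginary parts of order $\eps^{-2}$, which restores compactness away from $X=0$. We use this to show that $\tH$ has, up to normalization and $L^2$ solutions, one zero energy solution of size $R^{-2}$. Testing against that solution identifies the limit of $\tH_\eps$. Finally \eqref{ABC} undoes the dilation.

In the Langer variable $t=\ln R$, with $\psi=R^{-2}\sum u_k\phi_k$ and $g=R^{-4}\sum g_k\phi_k$, the equation $L\psi=g$ reads
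\begin{equation}\label{ODE}
-\ddot u_k+\lambda_ku_k=g_k .
\end{equation}

We fix some cut-offs. Let $\chi(R)$ be smooth with values in $[0,1]$, equal to $1$ for $R\le1$ and to $0$ for $R\ge2$. Let $\zeta_\alpha$ be a smooth function of $|x_\alpha|/R$ with values in $[0,1]$, equal to $1$ on $[0,\frac34]$ and to $0$ on $[\frac45,1]$. The open cones $|x_\alpha|<\frac34R$ cover $\R^6\setminus\{0\}$, since $\sum|x_\alpha|^2=\frac32R^2$. The support of $\zeta_\alpha$ avoids the other two planes, on which $|x_\alpha|=\frac{\sqrt3}2R$.

A smooth function $\rho$ is \emph{admissible} if $\nabla_{x_\alpha}\rho=0$ on each $\Pi_\alpha$. When working with one pair we drop the index $\alpha$, and all functions and cut-offs are then even in $x$.

\subsection{The angular operator}\label{subAng}
\begin{proof}[Proof of Proposition \ref{Angular}]
Near $\Sigma_\alpha$ use the coordinates $(\vartheta,\hat x,\hat y)\in(0,\vartheta_0)\times S^2\times S^2$. There $J_0^2$ times surface measure is $\cos^2\vartheta\,d\vartheta\,d\hat x\,d\hat y$, and $|\nabla f|$ dominates the gradient in the product metric. By Rellich's theorem the resolvent is compact.

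Let $A\phi=\lambda\phi$ with $\lambda\le1$. We may assume that $\phi$ has total angular momentum $\ell$. The distribution $(4-\Delta_{S^5}-\lambda)\phi$ belongs to $H^{-2}$ and is supported on the $\Sigma_\alpha$, which have codimension three. It is therefore a single layer. By symmetry its density on each $\Sigma_\alpha$ is the same spherical harmonic of degree $\ell$ in $\hat y_\alpha$. Inverting $4-\Delta_{S^5}-\lambda$ gives
\[
\phi=\sum_\alpha\frac{F(\vartheta_\alpha)}{\sin\vartheta_\alpha\cos\vartheta_\alpha}Y(\hat y_\alpha),\qquad F''=\Bigl(\frac{\ell(\ell+1)}{\cos^2\vartheta}-\lambda\Bigr)F,
\]
with $F(0)=1$, $F(\pi/2)=0$ and $Y$ of degree $\ell$. On $\Sigma_\alpha$ the other two pairs have $\vartheta=\pi/3$ and direction $-\hat y_\alpha$. Hence
\[
\phi\sin\vartheta=(1+D\vartheta)Y(\hat y)+O(\vartheta^2),\qquad D=F'(0)+(-1)^\ell\tfrac8{\sqrt3}F(\tfrac\pi3).
\]
The natural boundary condition of $\mathfrak a$ is the Neumann condition at $\vartheta=0$. So a function of this form is an eigenfunction if and only if $D=0$.

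For $\ell\ge1$ the maximum principle gives $0\le F\le\min\{e^{-\vartheta},\cos^{\ell+1}\vartheta\}$. Thus $F'(0)\le-1$ and $D\le-1+1/\sqrt3<0$. For $\ell=0$ we need $-F'(0)/F(\pi/3)=8/\sqrt3$. If $\lambda=\nu^2\in[0,1]$, the quotient is $\nu\cos(\pi\nu/2)/\sin(\pi\nu/6)\le2$. If $\lambda=-\nu^2<0$, it is
\[
\frac{\nu\cosh(\pi\nu/2)}{\sinh(\pi\nu/6)}=\nu\coth\frac{\pi\nu}6\,\Bigl(2\cosh\frac{\pi\nu}3-1\Bigr),
\]
which increases strictly from $6/\pi$ to $\infty$. The only solution is $\nu=s$.
\end{proof}

Let $h_0$ be the point interaction of infinite scattering length on $L^2(\R^3)$. In the $s$-wave it is the Neumann Laplacian acting on $|x|\psi$, and in the other partial waves it is the free operator. Put $T_0=h_0-\Delta_y\ge0$. Since $D(h_0)\subseteq H^{1/4}(\R^3)$, we have $D(T_0)\subseteq H^{1/4}(\R^6)$.

\begin{lemma}\label{Test}
Let $\Phi=\nu(R)\phi_k$ with $\nu\in C_0^\infty(\R_+)$, and let $\rho$ be admissible and supported in $\operatorname{supp}\zeta_\alpha$. Then $\rho\Phi\in D(T_0)$, and $T_0\rho\Phi=-\Delta(\rho\Phi)$ away from $\Pi_\alpha$.
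\end{lemma}
\begin{proof}
By partial waves, the form of $T_0$ is $\int|x|^{-2}|\nabla(|x|\psi)|^2$ on its maximal domain. Put $J=R^{-2}J_0$ and $\mathfrak q[Jf]=\int J^2(|\nabla f|^2+R^{-2}Q|f|^2)$. For $Jf=R^{-2}u$ this equals $\int(\|\dot u\|^2+\mathfrak a[u])\,dt$. So $\Phi$ satisfies the weak equation for $\mathfrak q$ with right side $L\Phi\in L^2$.

For admissible $\rho$ we have $\operatorname{div}(J^2\nabla\rho)=O(J^2)$ locally. The flux of $J^2\nabla\rho$ through $|x|=\delta$ has density $O(\delta)$ with respect to $d\hat x\,dy$. Integration by parts against this field therefore leaves no term on the plane. It follows that $\rho\Phi$ also satisfies a weak equation with right side in $L^2$. The function $|x|J$ is smooth, positive and admissible near $\operatorname{supp}\zeta_\alpha\setminus\{0\}$, so the same integration by parts shows that $\mathfrak q$ agrees there with the form of $T_0$.
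\end{proof}

\subsection{Estimates away from the triple collision}
Put $\widetilde h_\eps=-\Delta_x+W_\eps$ and $T_\eps=\widetilde h_\eps-\Delta_y$, acting on functions even in $x$.

\begin{lemma}\label{Pair}
\begin{itemize}
\item[a)] The equation $\widetilde h_1\varphi=0$ has a radial solution $\varphi=|x|^{-1}+\varphi_1$ with $|\varphi_1|+|x||\nabla\varphi_1|\le C|x|^{-1}(1+|x|)^{-1}$.
\item[b)] For all $\eps>0$ we have $\|(1-\Delta_y)(T_\eps+1)^{-1}\|\le C$. For $z\notin[0,\infty)$ we have $(T_\eps-z)^{-1}\to(T_0-z)^{-1}$ in norm as $\eps\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider $w''=(\ell(\ell+1)r^{-2}+V)w$. Volterra iteration along rays gives one solution asymptotic to $r^{\ell+1}$ at zero and one asymptotic to $r^{-\ell}$ at infinity, both analytic in the sector. They are proportional on one ray if and only if they are on every ray. Hence condition 3) holds for $W$ too. For $\ell=0$ the iteration gives $|w-1|+(1+|r|)|w'|\le C(1+|r|)^{2-b}$, which proves a).

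Let $G_\kappa$ be convolution with $g_\kappa(x)=e^{-\kappa|x|}/(4\pi|x|)$. Choose a radial $v$ with $v^2=W$, and put $B(\kappa)=1+vG_\kappa v$. Since $W\in L^1$, dominated convergence gives, in Hilbert--Schmidt norm,
\[
B(\kappa)=B(0)-\frac\kappa{4\pi}\,v\,(v,\cdot)+o(\kappa)\qquad(\kappa\downarrow0).
\]
The operator $B(0)$ is Fredholm of index zero and symmetric for $(\cdot,\cdot)$. By 3) its kernel is spanned by $v\varphi$. Moreover $(v,v\varphi)=\int\Delta\varphi=-4\pi$, so $(v\varphi,B(\kappa)v\varphi)=-4\pi\kappa+o(\kappa)$. The Schur complement formula now yields $\kappa B(\kappa)^{-1}\to-(4\pi)^{-1}v\varphi\,(v\varphi,\cdot)$ in norm.

Let $S_\eps$ have the kernel $g_1(x-\eps x')v(x')$. It converges in Hilbert--Schmidt norm to $g_1(v,\cdot)$. Therefore
\[
(\widetilde h_\eps+1)^{-1}=G_1-S_\eps\,\eps B(\eps)^{-1}S_\eps^{T}\longrightarrow G_1+4\pi g_1(g_1,\cdot)=(h_0+1)^{-1}.
\]
The norm $\delta(\eps)$ of the difference is bounded on all of $\R_+$. For large $\eps$ this holds because $\|W_\eps\|_\infty\to0$. For intermediate $\eps$ it holds because $\widetilde h_1=e^{2i\beta}h(i\beta)$ has no spectrum on $(-\infty,0)$; this is where the dilation removes the dimers. By scaling,
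\[
\|(\widetilde h_\eps+\kappa^2)^{-1}-(h_0+\kappa^2)^{-1}\|=\kappa^{-2}\delta(\eps\kappa).
\]
A Fourier transform in $y$, with $\kappa^2=1+|p_y|^2$, gives b) for $z=-1$. Norm resolvent convergence at one point extends to the resolvent set of the limit \cite[Theorem IV.2.25]{Kato}.
\end{proof}

\begin{lemma}\label{Local}
Let $\Omega'\subset\Omega$ be annuli centred at $0$, with $\Omega$ at positive distance from $0$ and $\Omega'$ at positive distance from $\partial\Omega$. Consider symmetric $\psi\in H^2_{\rm loc}(\Omega)$, with $\psi\in H^2$ if $\Omega$ is unbounded. Put $I_\eps(\psi)=\|\psi\|_{L^2(\Omega)}+\|\tH_\eps\psi\|_{L^2(\Omega)}$.
\begin{itemize}
\item[a)] For $\eps\le1$ and admissible $\rho$,
\[
\|[\Delta,\rho]\psi\|_{L^2(\Omega')}\le C\bigl(\|\nabla\rho\|_\infty+\|\nabla^2\rho\|_\infty\bigr)I_\eps(\psi).
\]
\item[b)] If $\eps_n\to0$ and $I_{\eps_n}(\psi_n)$ is bounded, then along a subsequence $\psi_n\to\psi$ in $L^2_{\rm loc}(\Omega)$ and $\tH_{\eps_n}\psi_n\rightharpoonup g$. The limits satisfy \eqref{ODE}.
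\end{itemize}
\end{lemma}
\begin{proof}
Let $\zeta$ be $\zeta_\alpha$ times a radial cut-off which is supported in $\Omega$ and equals $1$ on $\Omega'$. On its support, $\tH_\eps-T_\eps$ is a potential of size $O(\eps^{b-2})$. Write $I=I_\eps(\psi)$ and $\mathsf r=\min\{|x|,1\}$.

We have $\mathsf r^2|W_\eps|\le C$. Multiplying $T_\eps\psi$ by $\mathsf r^2\zeta^2\bar\psi$ and integrating by parts gives $\|\mathsf r\zeta\nabla\psi\|\le CI$. Since $|\nabla_x\zeta|\le C\mathsf r$, Lemma \ref{Pair} b) then gives
\[
\|\Delta_y(\zeta^2\psi)\|\le C\|(T_\eps+1)\zeta^2\psi\|\le C\bigl(I+\|\zeta\nabla_y\psi\|\bigr).
\]
Pairing with $\psi$ we get $\|\zeta\nabla_y\psi\|^2\le CI(I+\|\zeta\nabla_y\psi\|)$, so $\|\zeta\nabla_y\psi\|\le CI$. This proves a), because $|\nabla_x\rho|\le\mathsf r(\|\nabla\rho\|_\infty+\|\nabla^2\rho\|_\infty)$ and the three cones cover $\Omega'$.

For b) take $\zeta$ with compact support. By a), $(T_{\eps_n}+1)\zeta\psi_n$ is bounded. By Lemma \ref{Pair} b), $\zeta\psi_n$ is within $o(1)$ of a bounded sequence in $D(T_0)\subseteq H^{1/4}$. So it is precompact in $L^2$. Its limit $\zeta\psi$ lies in $D(T_0)$, and $T_0\zeta\psi=g$ where $\zeta=1$. Now split $\Phi=\nu(R)\phi_k$ by an admissible partition of unity subordinate to the cones $|x_\alpha|<\frac34R$. Lemma \ref{Test} gives $(\Phi,g)=(L\Phi,\psi)$, which is \eqref{ODE}.
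\end{proof}

\subsection{The zero energy solutions}
Let $\Omega_0=\{R<e\}$ and $\Omega_j=\{e^j<R<e^{j+1}\}$ for $j\ge1$. Put
\[
m_j(\psi)=e^{-j}\|\psi\|_{L^2(\Omega_j)},\qquad m_j^*(g)=e^{j}\|g\|_{L^2(\Omega_j)}.
\]
For $j\geq1$, the substitution $\psi\mapsto e^{2j}\psi(e^jX)$ turns $\tH$ into $\tH_{e^{-j}}$, and it turns $m_j(\psi)$ and $m_j^*(\tH\psi)$ into $L^2$ norms over $\{1<R<e\}$. We use the Banach spaces of symmetric functions with norms
\[
\|\psi\|_\cX=\sup_jm_j(\psi),\qquad\|g\|_\cY=\sum_jm_j^*(g),
\]
so that $\cX=\cY^*$. Let $\cD=\{\psi\in\cX:\tH\psi\in\cY\}$ with the graph norm. Its elements lie in $H^2_{\rm loc}$. The outgoing and incoming waves of the contact problem are $\Phi^\pm=R^{-2\pm is}\phi_0$.

\begin{lemma}\label{Quasi}
There are $\Phi_*^\pm\in\cD$ such that, for $j\ge1$,
\[
m_j(\Phi_*^\pm-\Phi^\pm)+m_j\bigl(R\partial_R(\Phi_*^\pm-\Phi^\pm)\bigr)+m_j^*(\tH\Phi_*^\pm)\le Ce^{-j/2}.
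\]
\end{lemma}
\begin{proof}
By Proposition \ref{Angular}, on $\operatorname{supp}\zeta_\alpha$ we have $\Phi^\pm=\xi(y)/|x|+\varrho$. Here $\xi$ is a multiple of $|y|^{-1\pm is}$, and $\varrho$ is homogeneous and locally Lipschitz. The condition $D=0$ says that $\varrho$ vanishes on $\Pi_\alpha$, so $|\varrho|\le C|x|R^{-3}$. Since $\Phi^\pm$ is harmonic off the planes, $\Delta\varrho=-\Delta_y\xi/|x|$. This holds also in distributions, as $\nabla\varrho$ is locally bounded. Define
\[
\Phi_*^\pm=(1-\chi)\Bigl(\Phi^\pm+\sum_\alpha\zeta_\alpha\,\xi(y_\alpha)\varphi_1(x_\alpha)\Bigr).
\]
For $R\ge2$, in a narrow cone around $\Pi_\alpha$, this equals $\xi\varphi+\varrho$ and
\[
T_1\Phi_*^\pm=-(\Delta_y\xi)\varphi_1+W\varrho .
\]
The functions $\varphi_1$, $|x|\nabla\varphi_1$ and $|x|W$ are in $L^2(\R^3)$. Integrating first over $x$ gives the stated bounds in this cone, where the other potentials are $O(R^{-b})$. Outside the three narrow cones, $\Phi^\pm_*-\Phi^\pm$ and its $R\partial_R$ derivative are $O(R^{-3})$, and $\tH\Phi_*^\pm=O(R^{-5})$.
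\end{proof}

With $\chi_j=\chi(e^{-j}R)$, $j\ge1$, define the averaged Wronskian
\[
\wro_j(\psi',\psi)=\int\chi_j\bigl(\psi'\tH\psi-\psi\tH\psi'\bigr)=-\int\psi\,[\Delta,\chi_j]\psi',
\]
and set $c_j^\mp(\psi)=\pm(2is)^{-1}\wro_j(\Phi_*^\pm,\psi)$. If $\Phi^\pm_*$ is replaced by $\Phi^\pm$ in the last integral, these functionals return the coefficients of $c^+\Phi^++c^-\Phi^-$, and they vanish on the modes $k\ge1$. Write $c_j=(c_j^+,c_j^-)$. Lemma \ref{Quasi} gives $|c_j(\psi)|\le Cm_j(\psi)$ and, for $j'>j$,
\begin{equation}\label{Drift}
|c_{j'}(\psi)-c_j(\psi)|\le C\sum_{i\ge j}\bigl(m_i^*(\tH\psi)+e^{-i/2}m_i(\psi)\bigr).
\end{equation}
So $c=\lim c_j$ is a bounded linear map from $\cD$ to $\C^2$, with $c(\Phi_*^+)=(1,0)$ and $c(\Phi_*^-)=(0,1)$. Fix $\sigma$ with $1<\sigma<\sqrt{\lambda_1}$.

\begin{lemma}\label{ThreeShell}
There are $N$, $j_0$ and $C$ such that, for $j\ge j_0$ and symmetric $\psi\in H^2_{\rm loc}$,
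\[
m_j(\psi)\le e^{-\sigma N}\max_{|i-j|\le N}m_i(\psi)+C\Bigl(|c_j(\psi)|+\max_{|i-j|\le N}m_i^*(\tH\psi)\Bigr).
\]
\end{lemma}
\begin{proof}
Fix $N$ and suppose that no $j_0$ and $C$ work. Then there are $j_n\to\infty$ and $\psi_n$ with $m_{j_n}(\psi_n)=1$, for which the first maximum is at most $e^{\sigma N}$ and the last bracket tends to zero. Rescale by $e^{j_n}$ and apply Lemma \ref{Local} b). The limit $R^{-2}u$ solves $\ddot u_k=\lambda_ku_k$ for $-N<t<N+1$. Its $L^2$ norm over $\{1<R<e\}$ is $1$. By Lemma \ref{Quasi} and $c_{j_n}(\psi_n)\to0$, we have $u_0=0$.

Choose $t_-\in(-N,-N+1)$ and $t_+\in(N,N+1)$ with $\|u(t_\pm)\|\le e^{\sigma N}$. Solving the equations for $k\ge1$ between these points gives $\|u(t)\|\le2e^{\sigma N-\sqrt{\lambda_1}(N-1)}$ for $0<t<1$. For large $N$ this is a contradiction.
\end{proof}

\begin{pro}\label{Zero}
Let $\cN=\{\psi\in\cD:\tH\psi=0,\ c(\psi)=0\}$.
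\begin{itemize}
\item[a)] For $\psi,\psi'\in\cD$ we have $m_j(\psi-c^+(\psi)\Phi^+-c^-(\psi)\Phi^-)\to0$ and
\begin{equation}\label{Green}
(\psi',\tH\psi)-(\psi,\tH\psi')=2is\bigl(c^+(\psi')c^-(\psi)-c^-(\psi')c^+(\psi)\bigr).
\end{equation}
\item[b)] The map $\tH:\cD\to\cY$ has finite-dimensional kernel and closed range, and
\begin{equation}\label{Apriori}
\operatorname{dist}_\cX(\psi,\cN)\le C\bigl(\|\tH\psi\|_\cY+|c(\psi)|\bigr).
\end{equation}
\item[c)] The space $\cN$ is the kernel of $\tH$ in $\mathcal H$.
\item[d)] The vectors $c(\Psi)$ with $\Psi\in\cD$ and $\tH\Psi=0$ form a line in $\C^2$.
\end{itemize}
\end{pro}
\begin{proof}
a) Both claims hold for $\psi=\Phi_*^\pm$, so we may assume $c(\psi)=0$. Lemma \ref{ThreeShell} gives $\limsup m_j\le e^{-\sigma N}\limsup m_j$, hence $m_j(\psi)\to0$. By Lemma \ref{Local} a), $|\wro_j(\psi',\psi)|\le Cm_j(\psi)\|\psi'\|_\cD\to0$.

b) For $j\ge j_1$, \eqref{Drift} gives
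\[
|c_j(\psi)|\le C\bigl(m_{j_1}(\psi)+\|\tH\psi\|_\cY+e^{-j_1/2}\|\psi\|_\cX\bigr).
\]
Insert this in Lemma \ref{ThreeShell}, with $j_1$ so large that the multiples of $\|\psi\|_\cX$ can be absorbed. For some $R_0$ we obtain
\[
\|\psi\|_\cX\le C\bigl(\|\tH\psi\|_\cY+\|\psi\|_{L^2(R<R_0)}\bigr).
\]
Restriction to a ball is compact from $\cD$ to $L^2$. So both $\tH$ and $(\tH,c)$ have finite-dimensional kernel and closed range, and \eqref{Apriori} follows.

c) Let $\psi\in\cN$ and $M_j=\sup_{i\ge j}m_i(\psi)$. Then $|c_j(\psi)|\le Ce^{-j/2}M_j$ by \eqref{Drift}. Lemma \ref{ThreeShell} gives $M_{j+N}\le(e^{-\sigma N}+Ce^{-j/2})M_j$ for large $j$. Thus $M_j=O(e^{-\sigma j})$, and $\psi\in L^2$ because $\sigma>1$. Conversely, an $L^2$ solution has $m_j\to0$ and hence $c=0$.

d) By \eqref{Green} any two of these vectors are proportional. Suppose that all of them vanish. Then $c^+$ vanishes on the kernel of $\tH$, so $|c^+(\psi)|\le C\|\tH\psi\|_\cY$ by the closed range property. By Hahn--Banach there is $u\in\cX$ with $c^+(\psi)=(u,\tH\psi)$ for all $\psi\in\cD$. Compactly supported $\psi$ show that $\tH u=0$, so $c(u)=0$. Now \eqref{Green} gives $c^+\equiv0$, which is false for $\Phi_*^+$.
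\end{proof}

Fix a solution $\Psi$ with $c(\Psi)\ne0$ and define
\begin{equation}\label{Udef}
\tU=c^+(\Psi)/c^-(\Psi),\qquad U=e^{2s\beta}\,\tU .
\end{equation}
For the moment these numbers may be infinite and may depend on $\beta$.

\subsection{Convergence of the dilated operators}
In this subsection $\eps_n\to0$ and $\eps_n^{-2is}\to\omega$. We write $\tH_n=\tH_{\eps_n}$, $\cN_n=\ker\tH_n$ and $\tL=L_{\omega\tU}$. The space $\cN_n$ is a rescaling of the finite-dimensional space $\cN$. Its unit vectors therefore concentrate at the origin, uniformly, as $n\to\infty$. Put $\zeta_{\alpha,r}=\zeta_\alpha\cdot(1-\chi(R/r))$.

\begin{lemma}\label{Compact}
Let $\|\psi_n\|+\|\tH_n\psi_n\|$ be bounded, and put $\psi_n^{\rm in}(X)=\eps_n^2(\chi\psi_n)(\eps_nX)$. Along a subsequence the following holds.
\begin{itemize}
\item[a)] We have $\psi_n=\Theta_n+\psi_n^\circ$, where $\Theta_n\in\cN_n$ is bounded and $\psi_n^\circ\to\psi$ in $L^2_{\rm loc}(\R^6)$. Moreover $\psi\in D(\tL)$ and $\tH_n\psi_n\rightharpoonup\tL\psi$.
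\item[b)] For $u\in\cD$, with $\hat c^\pm=c^\pm(u)\lim\eps_n^{\mp is}$,
\[
(\tH u,\psi_n^{\rm in})\longrightarrow2is\bigl(\hat c^-d^+(\psi)-\hat c^+d^-(\psi)\bigr).
\]
If $\cN=\{0\}$, then $\psi_n^{\rm in}$ is bounded in $\cX$.
\item[c)] For $z\notin[0,\infty)$ and $r\ge2$, with $T_0$ taken for the pair $\alpha$,
\[
\limsup_n\bigl\|\zeta_{\alpha,r}\psi_n-(T_0-z)^{-1}\zeta_{\alpha,r}(\tH_n-z)\psi_n\bigr\|\le\frac{C_z}r\sup_n\bigl(\|\psi_n\|+\|\tH_n\psi_n\|\bigr).
\]
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{Local} a), $\tH_n(\chi\psi_n)$ is bounded in $L^2$. Summing over the shells with $\eps_ne^j\le2$, we see that $\tH\psi_n^{\rm in}$ is bounded in $\cY$. Also $c(\psi_n^{\rm in})=0$, by compact support. So \eqref{Apriori} bounds the distance in $\cX$ from $\psi_n^{\rm in}$ to $\cN$. Scaling back, we find $\Theta_n\in\cN_n$ with
\[
\|\psi_n-\Theta_n\|_{L^2(R<r)}\le Cr\qquad(\eps_n\le r\le1).
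\]
The case $r=1$ shows that $\Theta_n$ is bounded. Together with Lemma \ref{Local} b), the estimate gives convergence of $\psi_n^\circ=\psi_n-\Theta_n$ in $L^2_{\rm loc}(\R^6)$. The limit lies in $D(L)$, and $\tH_n\psi_n\rightharpoonup L\psi$. In the same way $\tH_n(\chi\psi_n)\rightharpoonup L(\chi\psi)$.

For $u\in\cD$, Proposition \ref{Zero} a) shows that $u_n=\eps_n^{-2}u(\cdot/\eps_n)$ tends to $\hat c^+\Phi^++\hat c^-\Phi^-$ in $L^2_{\rm loc}(\R^6)$. Hence
\[
(\tH u,\psi_n^{\rm in})=(u_n,\tH_n(\chi\psi_n))\longrightarrow\bigl(\hat c^+\Phi^++\hat c^-\Phi^-,L(\chi\psi)\bigr).
\]
Integration by parts in $t$ gives b). For $u=\Psi$ the left side vanishes, so $d^+(\psi)=\omega\tU d^-(\psi)$. This completes a).

Finally, Lemma \ref{Local} a) gives
\[
(T_{\eps_n}-z)\zeta_{\alpha,r}\psi_n=\zeta_{\alpha,r}(\tH_n-z)\psi_n+O(r^{-1})+o(1)
\]
in $L^2$, and Lemma \ref{Pair} b) yields c).
\end{proof}

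Call $z$ \emph{good} if $z\notin[0,\infty)$ and $z$ is not an eigenvalue of $\tL$. For good $z$ we have the implication
\begin{equation}\label{Approx}
\|\psi_n\|=1,\quad(\tH_n-z)\psi_n\to0\qquad\Longrightarrow\qquad\operatorname{dist}(\psi_n,\cN_n)\to0 .
\end{equation}
Indeed, the limit in a) solves $\tL\psi=z\psi$ and hence vanishes, while c) excludes mass at infinity.

A zero eigenvalue of $\tH$ could in principle carry a Jordan block. The self-adjointness of $H$ rules this out.

\begin{lemma}\label{Gram}
The form $(\cdot,\cdot)$ is non-degenerate on $\cN$.
\end{lemma}
\begin{proof}
Choose a good $z$ with $\im(e^{-2i\beta}z)>0$, and put $z_n=\eps_n^2z$. For $f\in\cP$ let $u_n=z_n(\tH-z_n)^{-1}f_{i\beta}$. By \eqref{ABC} and the self-adjointness of $H$, the numbers $(f'_{i\beta},u_n)$ are bounded for each $f'\in\cP$.

Suppose that $\|u_n\|\to\infty$ along a subsequence. Apply \eqref{Approx} to the unitary rescalings of $u_n/\|u_n\|$. It shows that $u_n/\|u_n\|$ accumulates at a unit vector of $\cN$. This vector is annihilated by all $f'_{i\beta}$, which is impossible.

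So $u_n$ is bounded. Since $\tH u_n=z_n(u_n+f_{i\beta})\to0$, any weak limit $u$ lies in $\cN$. For $\Theta\in\cN$ we have $(\Theta,u_n)=-(\Theta,f_{i\beta})$, hence $(\Theta,u)=-(\Theta,f_{i\beta})$. If $\Theta$ annihilates $\cN$, it therefore annihilates every $f_{i\beta}$, and $\Theta=0$.
\end{proof}

Let $\mathsf K_n$ be the projection onto $\cN_n$ along its annihilator for $(\cdot,\cdot)$. Its norm does not depend on $n$. It tends strongly to zero, and $\mathsf K_n\tH_n=0$ on $D(\tH_n)$.

\begin{pro}\label{Norm}
If $z$ is good, then $\tH_n-z$ is invertible for large $n$, and
\[
\bigl\|(\tH_n-z)^{-1}(1-\mathsf K_n)-(\tL-z)^{-1}\bigr\|\longrightarrow0 .
\]
\end{pro}
\begin{proof}
A sequence as in \eqref{Approx} would satisfy both $\psi_n-\mathsf K_n\psi_n\to0$ and $\mathsf K_n\psi_n=-z^{-1}\mathsf K_n(\tH_n-z)\psi_n\to0$. So there is none, and $\tH_n-z$ is uniformly bounded below. Its adjoint is its complex conjugate. Hence it is invertible, with uniformly bounded inverse.

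Write $\mathcal R_n=(\tH_n-z)^{-1}(1-\mathsf K_n)$ and $\mathcal R=(\tL-z)^{-1}$. Let $g_n\rightharpoonup g$, and apply Lemma \ref{Compact} to $\psi_n=\mathcal R_ng_n$. As $\mathsf K_n\psi_n=0$, we have $\Theta_n=-\mathsf K_n\psi_n^\circ$. This tends to zero, because $\psi_n^\circ$ is bounded and does not concentrate at the origin. Hence $\mathcal R_ng_n\to\mathcal Rg$ in $L^2_{\rm loc}(\R^6)$.

This holds along every subsequence and for every weakly convergent $g_n$. A diagonal argument then shows that $\mathbf 1_B\mathcal R$ is compact and $\|\mathbf 1_B(\mathcal R_n-\mathcal R)\|\to0$ for each ball $B$. Part c) of Lemma \ref{Compact} gives
\[
\limsup_n\|\zeta_{\alpha,r}\mathcal R_n-(T_0-z)^{-1}\zeta_{\alpha,r}\|\le C/r .
\]
By weak convergence the same bound holds for $\mathcal R$. So $\limsup\|\mathcal R_n-\mathcal R\|\le C/r$ for every $r\geq2$.
\end{proof}

\subsection{Proofs of Theorems \ref{MainLimit} and \ref{MainRes}}
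\begin{proof}[Proof of Theorem \ref{MainLimit}]
Assume first that $\eps_n^{-2is}\to\omega$. Let $\im z>0$ and suppose that $z$ is not an eigenvalue of $L_{\omega U}$. Since $\gamma(e^\theta\kappa)=e^{2is\theta}\gamma(\kappa)$, the function
\[
\theta\longmapsto e^{2\theta}\bigl(f_\theta,(L_{e^{2is\theta}\omega U}-e^{2\theta}z)^{-1}g_\theta\bigr),\qquad f,g\in\cP,
\]
is analytic near the strip $0\le\im\theta\le\beta$. By \eqref{Flux} it is constant on $\R$, hence everywhere. By \eqref{ABC}, Proposition \ref{Norm} and $\mathsf K_n\to0$, its value at $i\beta$ is the limit of $(f,(H_{\eps_n}-z)^{-1}g)$. These resolvents are uniformly bounded, so they converge weakly to $(L_{\omega U}-z)^{-1}$.

For $g\in\mathcal H$ put $\psi_n=(H_{\eps_n}-z)^{-1}g$ and $\psi=(L_{\omega U}-z)^{-1}g$. We have $\im z\,\|\psi_n\|^2=\im\langle g,\psi_n\rangle\to\im\langle g,\psi\rangle$. By \eqref{Flux} this means
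\[
\im z\,\bigl(\lim\|\psi_n\|^2-\|\psi\|^2\bigr)=s\bigl(|d^-(\psi)|^2-|d^+(\psi)|^2\bigr).
\]
The left side is non-negative, and $g$ can be chosen so that $(d^+,d^-)\ne0$. Hence $|U|\le1$, and no $z$ in the upper half-plane has been excluded. The same identity shows that the convergence is strong exactly when $|U|=1$.

Every sequence $\eps_n\to0$ has subsequences along which $\eps_n^{-2is}$ converges, and different parameters give different resolvents. This proves the convergence criterion. It also shows that $U$ is unique, and in particular independent of $\beta$.

It remains to treat the dynamics. The spectral measures of $H_{\eps_n}$ in a state $f$ converge vaguely to a measure $\mu$ with Stieltjes transform $\langle f,(L_{U'}-z)^{-1}f\rangle$. Its mass is $\|f\|^2$, because $-iy(L_{U'}-iy)^{-1}\to1$ strongly as $y\to\infty$. So no mass is lost, and the Fourier transforms converge to $\int e^{-i\tau\lambda}d\mu(\lambda)$. For $\tau\ge0$ this equals $\langle f,e^{-i\tau L_{U'}}f\rangle$, since the two functions have the same Laplace transform. Polarization finishes the proof.
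\end{proof}

\begin{proof}[Proof of Theorem \ref{MainRes}]
Take $\eps_n=e^{-\pi n/s}$, so that $\omega=1$. The eigenvalues of $e^{-2i\beta}L_{\tU}$ off the ray $e^{-2i\beta}[0,\infty)$ are found from $\gamma(\kappa)=e^{-2s\beta}U$. They are the simple eigenvalues $-\kappa_*^2e^{2i\eta/s}e^{-2\pi k/s}$, $k\in\mathbb Z$, if $\eta/s+\beta<\pi/2$. Otherwise there are none. Consider
\[
Z=\{e^{-\pi/s}\kappa_*^2\le|z|\le e^{\pi/s}\kappa_*^2,\ a_1\le\arg z\le a_2\},
\]
with $\kappa_*=1$ if $U=0$. In case a) this compact set contains one eigenvalue, in its interior. In case b) it contains none.

Norm convergence in Proposition \ref{Norm} preserves compact parts of the resolvent set and the total multiplicity of isolated eigenvalues \cite[Section IV.3]{Kato}. The range of $\mathsf K_n$ contributes only the eigenvalue $0$. So for large $n$ the spectrum of $H_{\eps_n}(i\beta)$ in $Z$ is empty in case b). In case a) it is one simple eigenvalue, which tends to $-\kappa_*^2e^{2i\eta/s}$. Finally $H_{\eps_n}(i\beta)$ is unitarily equivalent to $\eps_n^{-2}H(i\beta)$, and the sets $\eps_n^2Z$ cover the sector near zero.
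\end{proof}

\section{No strong resolvent convergence}\label{sec4}
We now prove Theorem \ref{MainGen}. By Theorem \ref{MainLimit}, it shows that for generic $V_0$ the operators $H_\eps$ have no strong resolvent limit along any sequence $\eps_n\to0$. Throughout, $V$ is as in Theorem \ref{MainGen} and $V_0\in\cP$. The angle $\beta<\beta_0/2$ is small, depending only on $V$.

Multiplication by $\widetilde P$ maps $\cX$ to $\cY$, with norm controlled by that of $P\in\cP$. So $\cD$ and $c$ do not depend on $V_0$. We also use the following fact. If $F\ne0$ is symmetric and continuous, with $e^{-CR}F$ integrable for some $C$, then $\int\widetilde PF\ne0$ for some $P\in\cP$. Otherwise all moments of $F\exp(-e^{2i\beta}R^2)$ would vanish, and so would its Fourier transform, which is entire.

We call $V_0$ \emph{regular} if $\cN=\{0\}$. As $U\ne\infty$, we may normalize $c^-(\Psi)=1$.

\begin{lemma}\label{Regular}
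The regular $V_0$ form an open dense subset of $\cP$. On it, $(\tH,c^-):\cD\to\cY\oplus\C$ is an isomorphism, and $\Psi\in\cD$ and $U$ depend continuously on $V_0$. The condition $U\ne0$ is dense in this subset.
\end{lemma}
\begin{proof}
For regular $V_0$ the map is injective with closed range, by Proposition \ref{Zero}. Suppose that $(u,\mu)\in\cX\oplus\C$ annihilates the range. Then $\tH u=0$, so $u$ is a multiple of $\Psi$. Testing with $\Phi_*^+$ and using \eqref{Green} gives $u=0$, and then $\mu=0$. So the map is an isomorphism. Openness and continuity follow by a Neumann series.

If $\cN\ne\{0\}$, choose $\Theta\in\cN$ and $P\in\cP$ with $(\Theta,\widetilde P\Theta)\ne0$. Suppose that the $L^2$ kernel of $\tH+\delta\widetilde P$ has dimension at least $\dim\cN$ along a sequence $0\ne\delta\to0$. By \eqref{Apriori}, its vectors of $\cX$-norm one lie within $O(\delta)$ of $\cN$. Counting dimensions, $\Theta$ is the limit in $\cX$ of elements $\Theta_\delta$ of these kernels. But $0=(\Theta,\tH\Theta_\delta)=-\delta(\Theta,\widetilde P\Theta_\delta)$, a contradiction. So the dimension drops for small $\delta\ne0$, and finitely many such steps reach a regular potential.

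Finally, let $V_0$ be regular, and let a subscript $\delta$ refer to $V_0+\delta P$. Then \eqref{Green} gives $2is(\tU_\delta-\tU)=\delta(\Psi,\widetilde P\Psi_\delta)$. For suitable $P$ this is non-zero for small $\delta\neq0$.
\end{proof}

Next we detect the decay into a dimer. Let $\varphi_d$ be the ground state of $h$, with eigenvalue $-p^2$. It is radial and, by Volterra iteration, analytic and exponentially decaying in the sector. For small $z$ with $\im z\ge0$, put $q=\sqrt{p^2+z}$ and
\[
\Xi_z=\sum_\alpha\varphi_d(x_\alpha)\,\bigl(1-e^{-|y_\alpha|^2}\bigr)\frac{e^{iq|y_\alpha|}}{|y_\alpha|},\qquad f_z=(H-z)\Xi_z .
\]
Each term of $f_z$ contains $\varphi_d(x_\alpha)$ and, in addition, a Gaussian in $y_\alpha$, the potential of another pair, or $V_0$. Under a dilation by an angle at most $2\beta$, the factor $e^{-i\bar q|y|}$ grows at most like $e^{C\beta R}$. Also $R\le C(|x_\alpha|+|x_{\alpha'}|)$ for $\alpha\ne\alpha'$. So for small $\beta$ the function $\overline{f_z}$ is admitted in \eqref{ABC}, and $(\overline{f_z})_{i\beta}\in\cY$ depends continuously on $z$.

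Let $\widetilde\Xi$ be the continuation of $\overline{\Xi_0}(e^\theta X)$ to $\theta=i\beta$. It grows exponentially along the planes, while $\tH\widetilde\Xi=e^{-i\beta}(\overline{f_0})_{i\beta}\in\cY$. For regular $V_0$ define the decay amplitude
\[
a=(\Psi,\tH\widetilde\Xi).
\]
Let $u\in\cD$ solve $\tH u=\tH\widetilde\Xi$ with $c^-(u)=0$. By \eqref{Green}, $c^+(u)=-a/(2is)$.

\begin{lemma}\label{Loss}
If $V_0$ is regular and $a\ne0$, then $|U|<1$.
\end{lemma}
\begin{proof}
Suppose that $|U|=1$. Take $\eps=\eps_n=e^{-2\pi n/s}$ and $z=i\eps^2$. Choose $g\in\cP$ so that $\widetilde\psi=(L_{\tU}-ie^{2i\beta})^{-1}g_{i\beta}$ has $d^-(\widetilde\psi)\ne0$. By Theorem \ref{MainLimit}, $\psi_n=(H_\eps-i)^{-1}g$ converges strongly. Put $v_n=\eps^2\psi_n(\eps X)$, so that $(H-z)v_n=\eps^4g(\eps X)$. Since $(H-\bar z)\Xi_z=f_z+2i\eps^2\Xi_z$,
\[
\langle f_z,v_n\rangle=\bigl\langle\eps\Xi_z,\ \eps^3(g+2i\psi_n)(\eps X)\bigr\rangle .
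\]
We have $\|\eps\Xi_z\|\le C$, because $\im q$ is of order $\eps^2$. After the unitary rescaling by $\eps$, these functions concentrate on the planes $\Pi_\alpha$ and so tend weakly to zero. As $g+2i\psi_n$ converges strongly, $\langle f_z,v_n\rangle\to0$.

On the other hand, \eqref{ABC} gives $\langle f_z,v_n\rangle=e^{2i\beta}((\overline{f_z})_{i\beta},\widetilde v_n)$, where
\[
\widetilde v_n=\eps^2\widetilde\psi_n(\eps X),\qquad\widetilde\psi_n=(\tH_n-ie^{2i\beta})^{-1}g_{i\beta}\longrightarrow\widetilde\psi .
\]
By Lemma \ref{Compact} b), $\widetilde v_n$ is bounded in $\cX$. We may therefore replace $(\overline{f_z})_{i\beta}$ by $e^{i\beta}\tH u$, and $\widetilde v_n$ by $\widetilde\psi_n^{\rm in}$, with an error $o(1)$. The same lemma now gives the limit $e^{3i\beta}a\,d^-(\widetilde\psi)\ne0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainGen}]
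\textbf{Part 1: Absorption is generic.} Let $V_0$ be regular with $a=0$, so that $c(u)=0$. For $V_0+\delta P$, \eqref{Green} gives
\[
a_\delta=(\Psi_\delta,\tH u+\delta\widetilde P\,\widetilde\Xi)=\delta\bigl(\Psi_\delta,\widetilde P(\widetilde\Xi-u)\bigr).
\]
Both $\Psi$ and $\widetilde\Xi-u$ solve the zero energy equation. The second is non-zero, since $\widetilde\Xi\notin\cX$. By unique continuation \cite[Theorem XIII.63]{RS}, neither vanishes on an open set. They are continuous, so their product is not identically zero. Hence $a_\delta\ne0$ for suitable $P$ and small $\delta\ne0$. With Lemmas \ref{Regular} and \ref{Loss} we conclude that the regular $V_0$ with $0<|U|<1$ form an open dense set.

\medskip\noindent\textbf{Part 2: Absorption can be made weak.} We add a three-body force at a much larger scale. Put $P(R)=\delta e^{-R^2}$ and consider
\begin{equation}\label{Barrier}
\ddot u_0=\bigl(-s^2+e^{2t}P(e^t)\bigr)u_0 .
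\end{equation}
A solution behaves like $d^+e^{ist}+d^-e^{-ist}$ at each end. The ratio $d^+/d^-$ at $+\infty$ is a M\"obius function $\mathcal M$ of the ratio at $-\infty$. Since $|d^-|^2-|d^+|^2$ is conserved, $\mathcal M$ is an automorphism of the unit disc. First order perturbation theory gives $\mathcal M(0)=\delta\,\Gamma(1-is)/(4is)+O(\delta^2)$. Fix $\delta\ne0$, independently of $V_0$, so small that $\mathcal M(0)\ne0$ and $R^2|\widetilde P|\le1$.

Let $V_0$ be regular with $0<|U|<1$, and let $\mathrm d$ be the hyperbolic distance in the disc. Choose $|\omega|=1$ with
\[
\mathrm d(0,\mathcal M(\omega U))=\mathrm d(0,U)+\mathrm d(0,\mathcal M(0)).
\]
Choose $\eps_n\to0$ with $\eps_n^{-2is}=\omega$, and put $P_n=\eps_n^2P(\eps_nR)\in\cP$. We claim that $V_0+P_n$ is regular for large $n$, and that its reflection coefficient satisfies $|U_n|\to|\mathcal M(\omega U)|$.

Let $\Psi_n\in\cD$ be any solutions of $(\tH+\widetilde P_n)\Psi_n=0$ with $\|\Psi_n\|_\cX=1$. Put $\psi_n=\eps_n^{-2}\Psi_n(\cdot/\eps_n)$. By Lemma \ref{Local} b), a subsequence converges in $L^2_{\rm loc}$ to some $\psi$. Its coefficients are bounded solutions of $\ddot u_k=(\lambda_k+e^{2t}\widetilde P)u_k$. For $k\ge1$ the real part of the bracket is at least $\lambda_1-1>0$, so $u_k=0$. Lemma \ref{Compact} a), applied to $\chi(R/2)\psi_n$, shows that $u_0$ satisfies the condition $d^+=\omega\tU d^-$ at $-\infty$.

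By \eqref{Drift}, $|c(\Psi_n)-c_j(\Psi_n)|$ is uniformly small when $\eps_ne^j$ is large. By Lemma \ref{Quasi} it follows that $\eps_n^{\mp is}c^\pm(\Psi_n)$ converge to the coefficients of $u_0$ at $+\infty$. If $u_0$ were zero, then $\|\widetilde P_n\Psi_n\|_\cY+|c(\Psi_n)|\to0$, contradicting \eqref{Apriori}. So $u_0\ne0$ and $c(\Psi_n)\ne0$ for large $n$. As the $\Psi_n$ were arbitrary, this proves regularity.

Finally, $u_0$ is a solution of \eqref{Barrier} evaluated at $t+i\beta$, and this shift multiplies both ratios by $e^{-2s\beta}$. By \eqref{Udef} the claim follows.

We can thus increase $\mathrm d(0,U)$ by at least $\frac12\mathrm d(0,\mathcal M(0))$, keeping $V_0$ regular and $|U|<1$. Repeating the step brings $|U|$ arbitrarily close to $1$.
\end{proof}

\end{document}
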